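\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\HH}{\boldsymbol{H}}
\newcommand{\OO}{\boldsymbol{O}}
\newcommand{\F}{\boldsymbol{F}}
\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\vol}{\operatorname{vol}}

\title[Tight embeddings of connected sums of projective planes]
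{Tight embeddings of the Klein bottle and of connected sums of projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed non-orientable surface has a smooth substantial
embedding in $\R^4$ which is tight, that is, of minimal total absolute curvature.
For the Klein bottle and the projective plane with one handle, this settles the
two remaining cases of Kuiper's existence problem for smooth tight surfaces.
The same construction gives smooth tight embeddings, in $\R^7$, $\R^{13}$ and
$\R^{25}$, of all connected sums of complex, quaternionic or octonionic projective
planes in which both orientations occur. In particular, every closed simply
connected smooth $4$-manifold with odd indefinite intersection form is
homeomorphic to a smooth tight submanifold of $\R^7$.
\end{abstract}

\maketitle

\section{Introduction}

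All manifolds and maps are of class $C^\infty$ unless otherwise stated, and
closed manifolds are assumed to be connected.
Let $f:M^n\to\R^N$ be an immersion of a closed manifold, with unit normal
bundle $B$ and Lipschitz--Killing curvature $G$.
Its {\it total absolute curvature} is
$$
\tau(M,f)=\frac{1}{\vol(S^{N-1})}\int_B|G|\,d\mu_B .
$$
The Chern--Lashof inequality \cite{CL1,CL2} (see also \cite{CR}) states that
\begin{equation}\label{eq:CL}
\tau(M,f)\geq\beta(M):=\sum_{i=0}^n\dim H_i(M;\Z_2).
\end{equation}
The immersion is {\it tight} if equality holds, and {\it substantial} if its image
lies in no affine hyperplane.
Around 1960, Kuiper began to determine which surfaces have substantial tight
immersions in which Euclidean spaces. His results, together with a theorem of
Haab, give the following list.

\begin{fact}[\cite{K1,K2,K3,Haab}; see \cite{BK,CR}]\label{fa:known}
Let $M$ be a closed surface with Euler characteristic $\chi(M)$.
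\begin{itemize}
\item[$(1)$] $M$ has a tight immersion in $\R^3$ if and only if $M$ is orientable
or $\chi(M)\leq-2$.
\item[$(2)$] The sphere has no substantial tight immersion in $\R^4$.
All other orientable surfaces have one, and so do the projective plane and the
non-orientable surfaces with $\chi(M)\leq-2$.
\item[$(3)$] For $N\geq5$, $M$ has a substantial tight immersion in $\R^N$ if and
only if $N=5$ and $M$ is the projective plane.
\end{itemize}
\end{fact}

Two surfaces are missing from $(2)$: the Klein bottle $(\chi=0)$ and the
projective plane with one handle $(\chi=-1)$.
Whether they have smooth tight immersions in $\R^4$ is a long-standing problem;
see the survey of Banchoff and K\"uhnel \cite[Section~1.3]{BK}.
Tight {\it polyhedral} embeddings of these surfaces were found by Banchoff
\cite{Ban} and K\"uhnel \cite{Ku1}. This does not decide the smooth problem:
the surface with $\chi=-1$ has a tight polyhedral immersion in $\R^3$ \cite{Cer},
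but no smooth one \cite{Haab}.

The analogous problem for $(k-1)$-connected manifolds of dimension $2k\geq4$ was
studied by Kuiper \cite{K4} and Thorbergsson \cite{Th}.
To our knowledge, the smooth tight examples found so far are
spheres; connected sums of copies of $S^k\times S^k$ \cite{Heb}; and the complex,
quaternionic and octonionic projective planes \cite{Tai,K4}.
None of them has an odd intersection form of rank greater than one.
Thorbergsson found strong obstructions, for instance for the $K3$ surface
(see also Fact~\ref{fa:Th}). In the polyhedral category, by contrast, K\"uhnel
\cite{Ku2} realized most homeomorphism types of simply connected PL
$4$-manifolds with indefinite intersection form.

In another direction, Yamauchi \cite{Y} extended \eqref{eq:CL} to a class of
maps with singularities called admissible frontals. His idea is to count the
critical points of height functions on the singular set together with those on
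the regular set, so that the singular set carries its own share of the total
absolute curvature. A similar count appears below, where we construct a tight {\it frontal}, and
then remove its singularities without changing the count.
We settle both missing cases.

\begin{introtheorem}\label{thm:A}
Every closed non-orientable surface admits a smooth substantial tight embedding
in $\R^4$. In particular, this holds for the Klein bottle and for the projective
plane with one handle.
\end{introtheorem}

An explicit tight Klein bottle is given in Example~\ref{ex:Klein}.
The construction works equally over the complex numbers $\C$, the quaternions
$\HH$ and the octonions $\OO$. We write $\overline{M}$ for an oriented manifold $M$
with its orientation reversed, and $\ell M$ for the connected sum of $\ell$
copies of $M$.

\begin{introtheorem}\label{thm:B}
Let $\F$ be $\C$, $\HH$ or $\OO$, and let $k=\dim_{\R}\F$.
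For all integers $\ell,m\geq1$, the $2k$-dimensional manifold
$$
\ell\,\F P^2\,\#\,m\,\overline{\F P^2}
$$
admits a smooth substantial tight embedding in $\R^{3k+1}$.
\end{introtheorem}

Thus every odd indefinite unimodular form is the intersection form of a smooth
tight $(k-1)$-connected $2k$-manifold, for $k=2,4,8$. We do not decide the
definite case (Remark~\ref{rem:open}).

Both theorems come from one operation. We blow up a suitable point of a tight
submanifold and compose the embedding with the blow-down map. The result is a
frontal whose singular set contributes exactly $1$ to the total absolute curvature,
which is also the increase of $\beta$. We then push the singular set off the
point to which it was collapsed. The main observation is that this can be done
so that only critical points of the middle index are involved
(Lemma~\ref{le:neutral}); their number is then fixed by the Euler characteristic.
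Our frontals are not admissible in the sense of \cite{Y}.

Several ingredients have precedents. Inserting saddle-shaped pieces is Kuiper's
way of adding handles to tight surfaces. Truncation of a vertex
(see \cite{BK,Ku2}) is a polyhedral counterpart of our blow-up. For surfaces,
the piece that we insert has the same symmetry and growth as the complete
minimal M\"obius band in $\R^4$ \cite{Ol,FS}.

In Section~\ref{sec:model}, we set up the counting of critical points and study
the local model. Section~\ref{sec:proof} contains the proofs of
Theorems~\ref{thm:A} and \ref{thm:B}. In Section~\ref{sec:cases}, we draw the
consequences in each dimension. Appendix~\ref{app} verifies the classical example
from which the construction starts.

\section{Blow-ups and the total absolute curvature}\label{sec:model}

This section introduces neutral maps (Definition~\ref{def:neutral}) and the
points at which we can blow up (Definition~\ref{def:Hopf}).

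\subsection{Height functions and neutral maps}

Let $f:M^n\to\R^N$ be a smooth map. A point is {\it regular} if $f$ is an
immersion there, and {\it singular} otherwise. The map is a {\it frontal} if its
regular points are dense and, near every point, the image of $df$ is contained
in a smooth field of $n$-planes.

The {\it height functions} of $f$ are the functions $f\cdot\xi$ with
$\xi\in\R^N\setminus\{0\}$. Suppose that $M$ is closed. We say that $f$ is of
{\it Morse type} if $f\cdot\xi$ is a Morse function for almost every $\xi$.
In this case we put
\begin{equation}\label{eq:average}
\tau(M,f):=\frac{1}{\vol(S^{N-1})}\int_{S^{N-1}}\#\crit(f\cdot\xi,M)\,d\xi ,
\end{equation}
where $\#\crit(h,D)$ is the number of critical points of $h$ in $D$.
The integrand is locally constant on the open set of those $\xi$ for which
$f\cdot\xi$ is Morse. Every immersion is of Morse type, and for immersions
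\eqref{eq:average} agrees with the definition in the introduction
\cite{CL1,CL2,CR}. For admissible frontals it agrees with the total absolute
curvature of \cite{Y}.

\begin{definition}\label{def:neutral}
A smooth map $f:M^{2k}\to\R^N$ is {\it neutral} on a subset $D\subset M$ if every
non-degenerate critical point in $D$ of every height function of $f$ has index $k$.
\end{definition}

Neutrality is preserved by affine isomorphisms of the target, since these
permute the height functions up to additive constants.

\begin{lemma}\label{le:compare}
Let $M^{2k}$ be closed, and let $f,g:M\to\R^N$ be maps of Morse type which agree
outside a compact set $D$. If both are neutral on $D$, then $\tau(M,f)=\tau(M,g)$.
\end{lemma}

\begin{proof}
For almost every $\xi$, both $f\cdot\xi$ and $g\cdot\xi$ are Morse functions.
On the open set $M\setminus D$ they have the same critical points, with the same
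indices. For each of them, the sum of $(-1)^{\rm index}$ over all critical points
equals $\chi(M)$. Hence
$$
(-1)^k\,\#\crit(f\cdot\xi,D)=(-1)^k\,\#\crit(g\cdot\xi,D),
$$
and the assertion follows from \eqref{eq:average}.
\end{proof}

To check neutrality, we use the following remark from linear algebra.

\begin{lemma}\label{le:index}
Let $Q$ be a non-degenerate quadratic form on a $2k$-dimensional real vector space.
If $Q\geq0$ on some $k$-dimensional subspace and $Q\leq0$ on some $k$-dimensional
subspace $($possibly the same one$)$, then $Q$ has index $k$.
\end{lemma}

\begin{proof}
A negative definite subspace meets the first subspace only in $0$, so the index
of $Q$ is at most $k$. Likewise the index of $-Q$ is at most $k$.
The two indices add up to $2k$.
\end{proof}

\subsection{The Hopf map and blow-ups}

From now on, $\F$ is one of $\R,\C,\HH,\OO$, and $k=\dim_{\R}\F$. We set
$$
V:=\F\oplus\F\cong\R^{2k},\qquad W:=\R\oplus\F\cong\R^{k+1},
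$$
fix an orientation of $V$, and write $S^k$ for the unit sphere of $W$.
The {\it Hopf map} is
$$
\eta:V\to W,\qquad \eta(x,y):=(|x|^2-|y|^2,\;2x\bar y).
$$
It satisfies $|\eta(v)|=|v|^2$. For $c=(s,q)\in W$, define $P_c:V\to V$ by
$$
P_c(x,y):=(sx+qy,\;\bar qx-sy).
$$
In all four algebras we have $(x\bar y)\cdot q=x\cdot(qy)=(\bar qx)\cdot y$ and
$q(\bar qx)=|q|^2x$, where the dot is the Euclidean inner product.
Hence $P_c$ is symmetric and trace-free, and
\begin{equation}\label{eq:Clifford}
P_cv\cdot v=\eta(v)\cdot c,\qquad P_c^2=|c|^2I,\qquad
P_cP_{c'}+P_{c'}P_c=2(c\cdot c')I .
\end{equation}
(These operators form a Clifford system in the sense of \cite{FKM}.)
For $w\in S^k$, let $E_w$ be the $(+1)$-eigenspace of $P_w$. It has dimension $k$,
and its orthogonal complement is $E_{-w}$. If $z\in W$ is perpendicular to $w$,
then $P_z$ maps $E_{\pm w}$ into $E_{\mp w}$. Since $v\in E_w$ is equivalent to
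$P_wv\cdot v=|v|^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:fiber}
v\in E_w\quad\Longleftrightarrow\quad \eta(v)=|v|^2w .
\end{equation}

Consider the vector bundle
$$
\widetilde V:=\{(v,w)\in V\times S^k\mid v\in E_w\}
$$
over $S^k$, its zero section $\Sigma=\{0\}\times S^k$, and the map $\pi(v,w):=v$.
By \eqref{eq:fiber}, $\pi$ maps $\widetilde V\setminus\Sigma$ diffeomorphically
onto $V\setminus\{0\}$. If $k\geq2$, then $\widetilde V$ is simply connected, and we
orient it so that this diffeomorphism preserves orientation.
For $w_0\in S^k$, put
\begin{equation}\label{eq:chart}
v=x+P_zx,\qquad w=\frac{(1-|z|^2)w_0+2z}{1+|z|^2}
\qquad(x\in E_{w_0},\ z\in w_0^\perp).
\end{equation}
By \eqref{eq:Clifford}, we have $|v|^2=(1+|z|^2)|x|^2$ and
$$
(1+|z|^2)P_wv=(1-|z|^2)(x-P_zx)+2(P_zx+|z|^2x)=(1+|z|^2)v .
$$
Thus \eqref{eq:chart} trivializes $\widetilde V$ over $S^k\setminus\{-w_0\}$, and
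$(x,z)$ are coordinates centered at $(0,w_0)$.

Let $M$ be a $2k$-manifold, and let $\psi:\{v\in V\mid |v|<\rho\}\to M$ be a chart
with $\psi(0)=p$. The {\it blow-up} $\widetilde M$ of $M$ in the chart $\psi$ is
obtained by gluing $\pi^{-1}(\{|v|<\rho\})$ to $M\setminus\{p\}$ by means of
$\psi\circ\pi$. The natural map $\widetilde M\to M$, which collapses $\Sigma$ to
$p$, is again denoted by $\pi$. If $k\geq2$, an orientation of $M$ induces one of
$\widetilde M$.

To identify $\widetilde M$, recall that $\F P^2$ is the manifold of idempotent
Hermitian $3\times3$ matrices $(m_{ij})$ over $\F$ with trace $1$. In the affine
coordinates
$$
\bigl((m_{13},m_{23}),\ (m_{11}-m_{22},2m_{12}),\ m_{33}\bigr)\in V\oplus W\oplus\R,
$$
it is the union of the images of the two embeddings
\begin{equation}\label{eq:plane}
V\ni v\mapsto\frac{(v,\eta(v),1)}{1+|v|^2},\qquad
\widetilde V\ni(u,w)\mapsto\frac{(u,w,|u|^2)}{1+|u|^2}.
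\end{equation}
The first is the usual affine chart, and we use it to orient $\F P^2$ when $k\geq2$.
The second covers the complement of the origin $o$ of this chart, and it sends
$\Sigma$ to the line at infinity. They are related by the inversion $u=v/|v|^2$.

\begin{lemma}\label{le:sum}
If $k=1$, then $\widetilde M$ is diffeomorphic to $M\#\R P^2$.
If $k\geq2$ and $M$ is oriented, then $\widetilde M$ is diffeomorphic, as an
oriented manifold, to $M\#\overline{\F P^2}$ when $\psi$ preserves orientation,
and to $M\#\F P^2$ when $\psi$ reverses it.
\end{lemma}

\begin{proof}
Let $0<r<\rho$. The blow-up replaces the ball $\psi(\{|v|\leq r\})$ by
$\pi^{-1}(\{|v|\leq r\})$. By \eqref{eq:plane}, the latter is the complement in
$\F P^2$ of the open ball of radius $1/r$ in the affine chart, and collars of the
two boundary spheres are identified by the inversion. Hence $\widetilde M$ is a
connected sum of $M$ and a projective plane. Since the inversion reverses
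orientation, the oriented manifold $\widetilde V$ is
$\overline{\F P^2}\setminus\{o\}$ when $k\geq2$. This gives the stated orientations.
\end{proof}

The next lemma counts the critical points on $\Sigma$. It plays the role that
\cite[Lemma~3.1]{Y} plays for singular points of the first kind.

\begin{lemma}\label{le:singular}
Let $h$ be a smooth function near $0\in V$ with $dh_0\neq0$. Then $h\circ\pi$ has
exactly one critical point on $\Sigma$, and this point is non-degenerate.
\end{lemma}

\begin{proof}
Let $a\neq0$ be the gradient of $h$ at $0$. By \eqref{eq:chart}, the image of $d\pi$
at $(0,w)$ is $E_w$. So $(0,w)$ is critical if and only if $a\in E_{-w}$.
By \eqref{eq:fiber}, this means that $w$ equals $w_0:=-\eta(a)/|a|^2$.
In the coordinates \eqref{eq:chart},
$$
h\circ\pi=h(0)+P_za\cdot x+\tfrac12\operatorname{Hess}h_0(x,x)+O(|(x,z)|^3).
$$
The linear map $z\mapsto P_za$ from $w_0^\perp$ to $E_{w_0}$ is an isomorphism,
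because $|P_za|=|z||a|$. Thus the Hessian of $h\circ\pi$ has invertible off-diagonal
blocks and a vanishing $(z,z)$-block, and so it is non-degenerate.
\end{proof}

\subsection{The model frontal and its smoothings}

For a smooth even function $b$ defined near an interval $[-r,r]$, we put
$$
\Phi_b(v,w):=(v,\;b(|v|)\,w)\in V\oplus W\qquad((v,w)\in\widetilde V).
$$
This map is smooth near $D_r:=\{(v,w)\in\widetilde V\mid |v|\leq r\}$.
If $b(t)=t^2$, then $\Phi_b(v,w)=(v,\eta(v))$ by \eqref{eq:fiber}.
In this case $\Phi_b$ is a frontal with singular set $\Sigma$, the field of planes
being given by the tangent planes of the graph of $\eta$.
If instead $b>0$, then $\Phi_b$ is an embedding, since $(v,y)\mapsto(v,y/|y|)$ is a
smooth left inverse.

\begin{lemma}\label{le:neutral}
Suppose that
\begin{equation}\label{eq:profile}
b''(t)\geq0\quad\text{and}\quad t\,b'(t)\leq4\,b(t)\qquad(0\leq t\leq r).
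\end{equation}
Then $\Phi_b$ is neutral on $D_r$.
\end{lemma}

\begin{proof}
A height function has the form
$$
h(v,w)=a\cdot v+b(|v|)\,c\cdot w\qquad(a\in V,\ c\in W).
$$
Let $(v_0,w_0)\in D_r$ be a non-degenerate critical point, with Hessian $Q$.
Write $v_0=tu$, where $t\in[0,r]$ and $u\in E_{w_0}$ is a unit vector (arbitrary if
$t=0$), and set $\lambda:=c\cdot w_0$.

First we restrict $h$ to the fiber $E_{w_0}$, where it equals
$a\cdot v+\lambda b(|v|)$. Differentiating in the direction $u$, we get
\begin{equation}\label{eq:first}
a\cdot u=-\lambda b'(t).
\end{equation}
The Hessian of $v\mapsto b(|v|)$ at $v_0$ has the eigenvalue $b''(t)$ in the direction
$u$, and $b'(t)/t$ in the perpendicular directions; the latter is read as $b''(0)$
if $t=0$. Both are non-negative, because $b'(0)=0$ and $b''\geq0$.
Hence, on the $k$-dimensional tangent space of the fiber, $Q$ is $\lambda$ times a
non-negative form.

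Next, for a unit vector $z\in w_0^\perp$, we consider the curve
$$
\gamma(\theta):=\bigl(t(\cos\theta\,u+\sin\theta\,P_zu),\
\cos2\theta\,w_0+\sin2\theta\,z\bigr).
$$
For small $\theta$, this is the point of $\widetilde V$ with coordinates
$(t\cos\theta\,u,\ \tan\theta\,z)$ in \eqref{eq:chart}.
Its $V$-component has constant length $t$. Since $\gamma(0)$ is a critical point,
\eqref{eq:first} yields
$$
Q(\gamma'(0))=(h\circ\gamma)''(0)=-t\,a\cdot u-4\lambda b(t)
=\lambda\,\bigl(t\,b'(t)-4\,b(t)\bigr).
$$
Here $\gamma'(0)=(tP_zu,2z)$. Hence, on the $k$-dimensional subspace
$\{(tP_zu,2z)\mid z\in w_0^\perp\}$, $Q$ is $\lambda$ times a non-positive form.

Whatever the value of $\lambda$, the form $Q$ is non-negative on one of these two
subspaces and non-positive on the other. By Lemma~\ref{le:index}, its index is $k$.
\end{proof}

\subsection{Hopf points}

For an immersion $f:M^{2k}\to\R^{3k+1}$, we regard the second fundamental form
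$\alpha_p$ at $p$ as taking values in the quotient $\R^{3k+1}/df_p(T_pM)$.
In this form it is an affine invariant.

\begin{definition}\label{def:Hopf}
A point $p\in M$ is a {\it Hopf point} of $f$ if there are linear isomorphisms
$A:V\to T_pM$ and $L:W\to\R^{3k+1}/df_p(T_pM)$ such that
$$
\alpha_p(Av,Av)=2L\eta(v)\qquad(v\in V).
$$
We call $A$ a {\it Hopf frame}. If $k\geq2$ and $M$ is oriented, a Hopf point is
{\it positive} (resp.\ {\it negative}) if it has a Hopf frame which preserves
(resp.\ reverses) orientation.
\end{definition}

Since $\eta$ is surjective, an immersion with a Hopf point is substantial.
Every point of the graph $v\mapsto(v,\eta(v))$ is a Hopf point, with the identity
as a Hopf frame. Smoothing the model frontal creates a Hopf point of the other sign.

\begin{lemma}\label{le:sign}
Suppose that $b(t)=\delta+t^2$ near $t=0$, where $\delta>0$, and let
$w_0=(1,0)\in S^k$. Then $(0,w_0)\in\widetilde V$ is a Hopf point of $\Phi_b$.
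If $k\geq2$, it is negative.
\end{lemma}

\begin{proof}
We have $E_{w_0}=\F\oplus\{0\}$ and $w_0^\perp=\{0\}\oplus\F$.
Substituting $(x,0)$ and $(0,\bar z)$ in \eqref{eq:chart}, we obtain coordinates
$(x,z)\in\F\oplus\F$ with
$$
v=(x,\;zx),\qquad w=\frac{(1-|z|^2,\;2\bar z)}{1+|z|^2}.
$$
In these coordinates,
$$
\Phi_b=\bigl(x,\ zx,\ \delta+|x|^2-2\delta|z|^2,\ 2\delta\bar z\bigr)+O(|(x,z)|^3)
\ \in\ \F\oplus\F\oplus\R\oplus\F .
$$
The tangent space at $(x,z)=0$ is the sum of the first and last summands. We identify
the quotient with the sum of the two middle ones. Then
$$
\alpha((x,z),(x,z))=2\,(zx,\ |x|^2-2\delta|z|^2).
$$
Put $\mu:=\sqrt{2\delta}$, $A(x',y'):=(\overline{y'},\,x'/\mu)$ and
$L(s,q):=(q/(2\mu),\,-s)$. Then
$$
\alpha(A(x',y'),A(x',y'))=2\,(x'\overline{y'}/\mu,\ |y'|^2-|x'|^2)=2L\eta(x',y'),
$$
so $A$ is a Hopf frame.

Now let $k\geq2$, so that $k$ is even. The differential of $\pi(x,z)=(x,zx)$ at
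$(1,0)$ is the identity. Hence the coordinates $(x,z)\in V$ are positively oriented.
Up to a positive scaling of one summand, $A$ is composed of the exchange of the two
summands, with determinant $(-1)^k=1$, and the conjugation of one summand, with
determinant $(-1)^{k-1}=-1$. Therefore $A$ reverses orientation.
\end{proof}

\section{Proof of Theorems A and B}\label{sec:proof}

We first show that blowing up a Hopf point raises the total absolute curvature by
exactly $1$, and then iterate this operation.

\subsection{Blowing up a Hopf point}

\begin{proposition}\label{prop:blowup}
Let $f:M^{2k}\to\R^{3k+1}$ be an embedding of a closed manifold, and let $p$ be a
Hopf point with Hopf frame $A$. Then there are a chart $\psi$ with $\psi(0)=p$ and
$d\psi_0=A$, and an embedding $\tilde f:\widetilde M\to\R^{3k+1}$ of the blow-up in
this chart, with the following properties.
\begin{itemize}
\item[$(1)$] $\tau(\widetilde M,\tilde f)=\tau(M,f)+1$.
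\item[$(2)$] $\tilde f$ has a Hopf point. If $k\geq2$ and $M$ is oriented, then
$\tilde f$ has both a positive and a negative Hopf point.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\hat L:W\to\R^{3k+1}$ be a linear lift of the map $L$ in
Definition~\ref{def:Hopf}. We use the affine isomorphism
$$
V\oplus W\ni(v,y)\mapsto f(p)+df_p(Av)+\hat Ly
$$
as coordinates on $\R^{3k+1}$. Near $p$, the embedding is then a graph over $V$.
That is, there is a chart $\psi:\{|v|<\rho\}\to M$ with $\psi(0)=p$, $d\psi_0=A$ and
$$
f(\psi(v))=(v,\ \eta(v)+R(v)),
$$
where the $2$-jet of $R$ vanishes at $0$. Let $U$ be the image of $\psi$.
Since $f$ is injective and $M\setminus U$ is compact, some open ball
$\mathcal B\subset V\oplus W$ about the origin is disjoint from $f(M\setminus U)$.

\medskip
\noindent{\it Step 1: removing the remainder.}
Fix a smooth function $\zeta:\R\to[0,1]$ which equals $0$ on $(-\infty,2]$ and $1$ on
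$[3,\infty)$. For small $\varepsilon\in(0,\rho/3)$, put
$R_\varepsilon(v):=\zeta(|v|/\varepsilon)R(v)$. Define $f_1:M\to\R^{3k+1}$ by
$$
f_1(\psi(v)):=(v,\ \eta(v)+R_\varepsilon(v))
$$
on $U$, and by $f_1:=f$ elsewhere. Then $f_1$ is an immersion, and it agrees with $f$
outside $D:=\psi(\{|v|\leq3\varepsilon\})$.

On $\{|v|\leq3\varepsilon\}$, the $j$-th derivatives of $R$ are
$O(\varepsilon^{3-j})$ for $j=0,1,2$. Hence the second derivatives of both $R$ and
$R_\varepsilon$ are $O(\varepsilon)$ there. Consider a height function
$a\cdot v+c\cdot(\eta(v)+R_\varepsilon(v))$ of $f_1$ on $D$. If $c=0$, it has no
critical point. If $c\neq0$, its Hessian differs from $2P_c$ by an operator of norm
at most $C\varepsilon|c|$, with $C$ independent of $\varepsilon$, $a$ and $c$.
The eigenvalues of $2P_c$ are $\pm2|c|$, each with multiplicity $k$. So the Hessian has
index $k$ when $C\varepsilon<2$. The same argument applies to $f$.

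We fix $\varepsilon$ so small that $f$ and $f_1$ are neutral on $D$, and
$f_1(D)\subset\mathcal B$. By Lemma~\ref{le:compare},
\begin{equation}\label{eq:step1}
\tau(M,f_1)=\tau(M,f).
\end{equation}

\medskip
\noindent{\it Step 2: passing to a frontal.}
Let $\widetilde M$ be the blow-up in the chart $\psi$, and put $f_2:=f_1\circ\pi$.
This is a frontal with singular set $\Sigma$. For almost every $\xi$, the function
$h=f_1\cdot\xi$ is Morse and $p$ is not one of its critical points.
On $\widetilde M\setminus\Sigma$, the critical points of $f_2\cdot\xi=h\circ\pi$
correspond to those of $h$. On $\Sigma$ there is exactly one more, and it is
non-degenerate, by Lemma~\ref{le:singular}. Thus $f_2$ is of Morse type, and
\begin{equation}\label{eq:step2}
\tau(\widetilde M,f_2)=\tau(M,f_1)+1 .
\end{equation}
The two terms on the right are the contributions of the regular set and of the
singular set.

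\medskip
\noindent{\it Step 3: removing the singularities.}
On $D_{2\varepsilon}\subset\widetilde M$, the map $f_2$ is the model frontal
$(v,w)\mapsto(v,|v|^2w)$. Choose a smooth even function $\varphi:\R\to[0,1]$ such that
\begin{equation}\label{eq:bump}
\varphi=1\ \text{ near }0,\qquad \varphi'\leq0\ \text{ on }[0,\infty),\qquad
\varphi=0\ \text{ on }[\varepsilon,\infty).
\end{equation}
For $\delta>0$ with $\delta\max|\varphi''|<2$, put
$$
b(t):=t^2+\delta\varphi(t).
$$
Then $b>0$, $b''>0$ and $t\,b'(t)\leq2t^2\leq4b(t)$.
Define $\tilde f:=\Phi_b$ on $D_{2\varepsilon}$ and $\tilde f:=f_2$ elsewhere.
Since $\Phi_b=f_2$ for $\varepsilon\leq|v|\leq2\varepsilon$, and since $b>0$, the map
$\tilde f$ is a smooth immersion.

We take $\delta$ so small that $\tilde f(\pi^{-1}(D))\subset\mathcal B$, and check that
$\tilde f$ is injective. On $\pi^{-1}(U)$ it is injective, because its $V$-component
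is $v$ and $\tilde f(0,w)=(0,\delta w)$. Outside $\pi^{-1}(D)$ it is injective, because
it equals $f\circ\pi$ there. Finally, a point of $\pi^{-1}(D)$ is mapped into
$\mathcal B$, while a point outside $\pi^{-1}(U)$ is not.
Hence $\tilde f$ is an embedding.

The maps $f_2$ and $\tilde f$ agree outside $D_\varepsilon$. Both $t^2$ and $b$ satisfy
\eqref{eq:profile}, so both maps are neutral on $D_\varepsilon$ by
Lemma~\ref{le:neutral}. Lemma~\ref{le:compare} gives
$\tau(\widetilde M,\tilde f)=\tau(\widetilde M,f_2)$.
Together with \eqref{eq:step1} and \eqref{eq:step2}, this proves $(1)$.

Over $\varepsilon<|v|<2\varepsilon$, the map $\tilde f$ is the graph of $\eta$, so it has
Hopf points there. For $k\geq2$ they are positive with respect to the orientation of
$\widetilde V$, and Lemma~\ref{le:sign} provides a negative one on $\Sigma$.
On the connected set $D_{2\varepsilon}$, the orientation of $\widetilde M$ is either
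that of $\widetilde V$ or its opposite. In both cases both signs occur, which
proves $(2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

We start from the map $f_0:\F P^2\to V\oplus W=\R^{3k+1}$ obtained by dropping the last
coordinate in \eqref{eq:plane}. In the affine chart,
\begin{equation}\label{eq:f0}
f_0(v)=\frac{(v,\eta(v))}{1+|v|^2}=(v,\eta(v))+O(|v|^3).
\end{equation}
Hence the origin $o$ is a Hopf point of $f_0$, and it is positive if $k\geq2$.
The following fact is classical; a direct proof is included in Appendix~\ref{app}.

\begin{fact}[cf.\ \cite{Tai,K4}]\label{fa:plane}
The map $f_0$ is an embedding, and $\tau(\F P^2,f_0)=3$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $k=1$. Every closed non-orientable surface is diffeomorphic to $m\,\R P^2$ for
some $m\geq1$, and $\beta(m\,\R P^2)=m+2$.
We claim that $m\,\R P^2$ has an embedding in $\R^4$ which has a Hopf point and total
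absolute curvature $m+2$. For $m=1$ we take $f_0$. The step from $m$ to $m+1$ is
Proposition~\ref{prop:blowup} together with Lemma~\ref{le:sum}.
These embeddings are tight, and they are substantial because they have Hopf points.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $M_{\ell,m}:=\ell\,\F P^2\#m\,\overline{\F P^2}$, so that
$\beta(M_{\ell,m})=\ell+m+2$. We claim that, for $\ell,m\geq1$, this manifold has an
embedding in $\R^{3k+1}$ which has Hopf points of both signs and total absolute
curvature $\ell+m+2$.

Applying Proposition~\ref{prop:blowup} to $f_0$ at the positive Hopf point $o$, we
obtain the claim for $M_{1,1}$, by Lemma~\ref{le:sum} and Fact~\ref{fa:plane}.
Suppose that it holds for $M_{\ell,m}$. Applying Proposition~\ref{prop:blowup} with an
orientation preserving Hopf frame gives the claim for $M_{\ell,m+1}$. Applying it with
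an orientation reversing Hopf frame gives the claim for $M_{\ell+1,m}$.
The claim follows by induction. As before, the embeddings are tight and substantial.
\end{proof}

\section{The $2$-, $4$-, $8$- and $16$-dimensional cases}\label{sec:cases}

We now combine our theorems with the known results in each dimension.

\subsection{The case $k=1$}

Fact~\ref{fa:known} and Theorem~\ref{thm:A} give the complete solution of the
existence problem for surfaces.

\begin{corollary}\label{cor:surfaces}
A closed surface $M$ has a smooth substantial tight immersion in $\R^N$ if and only if
one of the following conditions holds.
\begin{itemize}
\item[{\rm(a)}] $N=3$, and $M$ is orientable or $\chi(M)\leq-2$.
\item[{\rm(b)}] $N=4$, and $M$ is not the sphere.
\item[{\rm(c)}] $N=5$, and $M$ is the projective plane.
\end{itemize}
\end{corollary}

For the Klein bottle, Step~1 of the construction can be omitted, and the result is
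easy to describe.

\begin{example}\label{ex:Klein}
For $k=1$, we identify both $V$ and $W$ with $\C$, so that $\eta(v)=v^2$.
For a plane curve $\Gamma$, put
$$
K_\Gamma:=\{(t\,e^{i\theta},\ s\,e^{2i\theta})\in\C^2\mid(t,s)\in\Gamma,\ \theta\in\R\}.
$$
If $\Gamma_0$ is the circle $t^2+(s-\frac12)^2=\frac14$, then
$K_{\Gamma_0}=f_0(\R P^2)$. The bottom of this circle is the graph of
$$
b_0(t)=\tfrac12\bigl(1-\sqrt{1-4t^2}\bigr)\qquad(|t|\leq\tfrac14).
$$
Take $\varphi$ as in \eqref{eq:bump} with $\varepsilon=\frac14$, and take $\delta>0$ with
$\delta\max|\varphi''|<2$. Let $\Gamma$ be obtained from $\Gamma_0$ by replacing this
arc with the graph of $b:=b_0+\delta\varphi$.
{\it Then $K_\Gamma$ is a smooth tight Klein bottle in $\R^4$.}

Indeed, on $[0,\frac14]$ we have
$$
b_0''=\frac{2}{(1-4t^2)^{3/2}}\geq2,\qquad
t\,b_0'=\frac{2t^2}{\sqrt{1-4t^2}}\leq4t^2\leq4b_0 .
$$
So both $b_0$ and $b$ satisfy \eqref{eq:profile}. In particular, $\Gamma$ is a smooth
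convex curve in the half-plane $s>0$, symmetric about the $s$-axis.
Hence $K_\Gamma$ is an embedded copy of the quotient of $\Gamma\times S^1$ by
$(t,s,e^{i\theta})\mapsto(-t,s,-e^{i\theta})$, which is a Klein bottle.
Blow up $\R P^2$ at $o$ in the chart given by the $V$-component of $f_0$.
As in Step~2, the frontal $f_0\circ\pi$ has total absolute curvature $3+1$.
It equals $\Phi_{b_0}$ on $D_{1/4}$, and $K_\Gamma$ arises by replacing $\Phi_{b_0}$
with $\Phi_b$. By Lemmas~\ref{le:compare} and \ref{le:neutral}, the total absolute
curvature of $K_\Gamma$ is $4$.

One can also see directly that the new piece is a saddle surface. For
$X(t,\theta)=(te^{i\theta},b(t)e^{2i\theta})$, the normal vectors are
$$
\xi=\lambda\,(-b'e^{i\theta},\,e^{2i\theta})+\mu\,(-2ib\,e^{i\theta},\,it\,e^{2i\theta})
\qquad(\lambda,\mu\in\R),
$$
and
$$
(X_{tt}\cdot\xi)(X_{\theta\theta}\cdot\xi)-(X_{t\theta}\cdot\xi)^2
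=\lambda^2\,b''\,(t\,b'-4b)-4\mu^2\,(t\,b'-b)^2\leq0 .
$$
\end{example}

\subsection{The case $k=2$}

We use three standard results. An odd indefinite unimodular form is a direct sum of
copies of $(1)$ and $(-1)$ \cite{MH}. Two closed simply connected smooth $4$-manifolds
with isomorphic intersection forms are homeomorphic \cite{Fr}. Two such manifolds become
diffeomorphic after connected sum with sufficiently many copies of $S^2\times S^2$
\cite{Wall}.

\begin{corollary}\label{cor:four}
Let $M$ be a closed simply connected oriented smooth $4$-manifold.
\begin{itemize}
\item[$(1)$] If the intersection form of $M$ is odd and indefinite, then $M$ is
homeomorphic to a smooth tight submanifold of $\R^7$.
\item[$(2)$] If $M$ underlies a rational complex surface, then $M$ itself has a smooth
tight embedding in $\R^7$.
\item[$(3)$] For all sufficiently large $j$, the manifold
$M\#j(\C P^2\#\overline{\C P^2})$ has a smooth tight embedding in $\R^7$.
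\end{itemize}
\end{corollary}

\begin{proof}
In $(1)$, $M$ has the same intersection form as some $M_{\ell,m}$ with $\ell,m\geq1$,
so Theorem~\ref{thm:B} applies.
In $(2)$, $M$ is diffeomorphic to $S^2\times S^2$, to $\C P^2$, or to $M_{1,m}$ with
$m\geq1$. The product of two round spheres is tight, and the other cases are covered
by Fact~\ref{fa:plane} and Theorem~\ref{thm:B}.
In $(3)$, the manifold $M\#\C P^2\#\overline{\C P^2}$ has the same intersection form as
some $M_{\ell,m}$ with $\ell,m\geq1$. For large $j$, the two become diffeomorphic after
connected sum with $j-1$ copies of $S^2\times S^2$. Since $\C P^2\#(S^2\times S^2)$ is
diffeomorphic to $2\C P^2\#\overline{\C P^2}$, the manifold in $(3)$ is diffeomorphic to
$M_{\ell+j-1,\,m+j-1}$.
\end{proof}

\subsection{The cases $k=4$ and $k=8$}

In these dimensions, Theorem~\ref{thm:B} complements an obstruction due to
Thorbergsson, which is not used elsewhere in the paper.

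\begin{fact}[\cite{Th}]\label{fa:Th}
Let $M^{2k}$ be a closed $(k-1)$-connected manifold, $k\geq3$, whose $k$-th
Stiefel--Whitney class vanishes. Then every substantial tight immersion of $M$ has
codimension at most $2$.
\end{fact}

\begin{corollary}\label{cor:forms}
Let $k=4$ or $8$. An indefinite unimodular symmetric bilinear form over $\Z$ is the
intersection form of a closed $(k-1)$-connected $2k$-manifold with a smooth tight
immersion if and only if it is odd or has signature zero.
\end{corollary}

\begin{proof}
The odd indefinite forms are realized by Theorem~\ref{thm:B}. An even form of signature
zero is a sum of hyperbolic planes \cite{MH}. It is therefore the form of a connected
sum of copies of $S^k\times S^k$, which has a tight embedding by \cite{Heb}.

Conversely, let $M$ be tightly immersed, with even intersection form. Then the $k$-th
Wu class vanishes, and it equals the $k$-th Stiefel--Whitney class because $M$ is
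$(k-1)$-connected. By Fact~\ref{fa:Th}, the immersion has codimension at most $2$ in its
affine hull. Since $M$ is $2$-connected, the normal bundle is trivial. Hence the
Pontryagin classes of $M$ vanish, and so does its signature, by Hirzebruch's theorem.
\end{proof}

\begin{remark}\label{rem:open}
Our construction does not reach the definite sums $\ell\,\F P^2$ with $\ell\geq2$ and
$k\geq2$. A summand $\F P^2$ is added at a negative Hopf point, and we obtain such a
point only after a summand $\overline{\F P^2}$ has been added. We do not know whether
$\C P^2\#\C P^2$ has a smooth tight immersion. The construction also relies on cut-off
functions, so it gives no information about real analytic tight immersions.
\end{remark}

\appendix
\renewcommand{\thesection}{\Roman{section}}

\section{Proof of Fact~\ref{fa:plane}}\label{app}

By \eqref{eq:plane}, the last coordinate of a point of $\F P^2\subset V\oplus W\oplus\R$
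equals $1-|y|$, where $y$ is its $W$-component. Hence $f_0$ is injective, and it is an
immersion wherever $y\neq0$, that is, away from $o$. At $o$ it is an immersion by
\eqref{eq:f0}. So $f_0$ is an embedding.

Let $h$ be the height function of $f_0$ given by $(a,c)\in V\oplus W$. Discarding a set
of measure zero, we may assume that $\sigma:=|c|$ is positive, and that both components
$a_\pm$ of $a$ in the splitting $V=E_{c/\sigma}\oplus E_{-c/\sigma}$ are non-zero.
In the second chart of \eqref{eq:plane},
$$
h(u,w)=\frac{a\cdot u+c\cdot w}{1+|u|^2}.
$$
A critical point with $u=0$ would satisfy $w=\pm c/\sigma$ and $a\perp E_w$, which we have
excluded. So all critical points lie in the affine chart, where
$$
h(v)=\frac{a\cdot v+P_cv\cdot v}{1+|v|^2}.
$$
At a critical point $v=v_++v_-$ with value $\lambda=h(v)$, we have
$a+2P_cv-2\lambda v=0$, that is,
$$
a_\pm=2(\lambda\mp\sigma)\,v_\pm .
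$$
Hence $\lambda\neq\pm\sigma$, and $v$ is determined by $\lambda$. Taking the inner product
with $v$ and using $\lambda(1+|v|^2)=a\cdot v+P_cv\cdot v$, we find $2\lambda=a\cdot v$.
Therefore
$$
4\lambda=\frac{|a_+|^2}{\lambda-\sigma}+\frac{|a_-|^2}{\lambda+\sigma}.
$$
After clearing denominators, this is a cubic equation for $\lambda$. Thus $h$ has at most
three critical points, and $\tau(\F P^2,f_0)\leq3$ by \eqref{eq:average}.
Since $\beta(\F P^2)=3$, equality follows from \eqref{eq:CL}. \qed

\end{document}
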